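\documentclass[a4paper,11pt]{amsart}

\usepackage[left=2.7cm,right=2.7cm,top=3.5cm,bottom=3cm]{geometry}
\usepackage{amsthm,amssymb,amsmath,amsfonts}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\BB}{\mathbb B}
\newcommand{\HH}{\mathbb H}
\newcommand{\T}{\mathbb T}
\newcommand{\bG}{\mathbf G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\Qb}{\bar\Q}
\newcommand{\lra}{\longrightarrow}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Gal}{\mathrm{Gal}}
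\newcommand{\Div}{\mathrm{Div}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Igs}{\mathrm{Igs}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\aut}{\mathrm{aut}}
\newcommand{\ari}{\mathrm{ar}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Coind}{Coind}

\begin{document}

\title[Uniformization at primes dividing the level]{On the $p$-adic uniformization of Shimura varieties at primes dividing the level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a Shimura curve or a compact unitary Shimura variety of signature $(n-1,1)$, with infinite level at a prime where the underlying group is $\GL_n(K)$. We prove that the quotient by $\GL_n(K)$ of the product of $X$ and Drinfeld's tower, formed over two distinct untilts, is symmetric in the two untilts. It follows that the \'etale cohomology of the quaternionic form of Darmon's mock Hilbert modular surface, of its coverings and of its analogues in higher dimension carries an involution which turns the Galois action coming from Drinfeld's tower into the one coming from $X$. This holds for every $p$-adic field $K$ and all torsion coefficients, with no residual hypothesis. As an application, we extend the uniformization theorem of Longo, Rotger and Vigni, in its Galois-theoretic form, to all dimensions.
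\end{abstract}

\maketitle

\section{Introduction}

Darmon's theory of Stark--Heegner points (\cite{Dar}) rests on an analogy. A $p$-arithmetic group $\Gamma$ acts discretely on the product of the complex and the $p$-adic half-planes, and one treats $\Gamma\backslash(\cH\times\cH_p)$ as if it were a Hilbert modular surface. The analogy has since guided the search for points of higher rank as well (\cite{DF}). One of its basic predictions is that the $p$-adic periods of this \emph{mock Hilbert modular surface}, which are defined by group cohomology, are those of a modular Jacobian. This was proved by Dasgupta (\cite{Das}) for modular curves. For Shimura curves it was conjectured by M.~Greenberg (\cite{Gr}) and proved by Longo, Rotger and Vigni (\cite{LRV}) and by Dasgupta and Greenberg (\cite{DG}). It is the counterpart, at a prime dividing the level, of the theorem of \v{C}erednik and Drinfeld.

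These proofs follow Greenberg and Stevens (\cite{GS}): two $\mathcal L$-invariants agree because each is the derivative of a Hecke eigenvalue along a $p$-adic family. The method has been carried over to totally real fields and to groups of higher rank (see \cite{GR} and \cite{BGW}). It compares only the extensions between adjacent graded pieces of a triangular Galois representation. It thus does not describe the whole representation in rank greater than two, and it does not apply to the coverings of $\cH_p$. Moreover, it exhibits no geometric relation between the mock surface and the Shimura curve.

The goal of this article is to prove such a relation. We realize the mock surface as a $p$-adic space in which $\cH$ is replaced by the Shimura curve, and we show that this space has a symmetry exchanging its two factors, as a Hilbert modular surface does. The argument uses no $p$-adic families. It works in every dimension, over every $p$-adic field, at every level of Drinfeld's tower and with torsion coefficients.

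We now state our results precisely. Fix a prime $p$ and embeddings of $\Qb$ into $\C$ and into $C:=\C_p$. Let $(\bG,\mathbf X)$ be a Shimura datum of abelian type with reflex field $E$ and Hodge cocharacter $\mu$, and let $K$ be the closure of $E$ in $C$. We assume that
\begin{itemize}
\item[(H1)] $\bG^{\rm ad}$ is anisotropic, and the rational points of the centre of $\bG$ are discrete in $\bG(\A_f)$;
\item[(H2)] $\bG_{\Q_p}=\mathrm{Res}_{K/\Q_p}\GL_n\times G'$ with $n\geq2$, and $\mu$ is $t\mapsto\mathrm{diag}(t,1,\dots,1)$ on the factor of $\bG_C$ indexed by the inclusion $K\subset C$ and is trivial on the other factors.
\end{itemize}
The setting of \cite{LRV} is the case where $\bG$ is the multiplicative group of an indefinite quaternion division algebra over $\Q$ split at $p$. Another case is that of an anisotropic unitary group over a totally real field, of signature $(n-1,1)$ at one real place and definite at the others, at a prime where it is isomorphic to $\GL_n$. Every pair $(n,K)$ arises in this way.

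Put $G:=\GL_n(K)$ and $G^\p:=G'(\Q_p)\times\bG(\A_f^p)$. Fix a compact open subgroup $U\subset G^\p$ that is small enough at some prime different from $p$ for $G_0U$ to be neat for every compact open $G_0\subset G$. Let $X_{G_0}$ be the Shimura variety of level $G_0U$, a smooth projective variety of dimension $n-1$ over $E$, and set $X:=\varprojlim X_{G_0}$. Then
\begin{equation}\label{complex}
X(\C)=\coprod_j\Gamma_j\backslash(\BB\times G),
\end{equation}
where $\BB$ is the complex ball of dimension $n-1$ and the $\Gamma_j\subset G$ are finitely many $S$-arithmetic groups, the \emph{Ihara groups}.

Let $\Omega\subset\PP^{n-1}_C$ be the complement of the $K$-rational hyperplanes. Drinfeld's tower consists of $G$-equivariant \'etale coverings $\Sigma_J\rightarrow\Omega$, indexed by the compact open subgroups $J$ of the multiplicative group of a central division algebra $D$ of degree $n$ over $K$. For $J=\cO_D^\times$ one has $\Sigma_J=\Omega\times\Z$. As $\BB$ is contractible, the cohomology of the \emph{mock Shimura variety} $\coprod_j\Gamma_j\backslash(\BB\times\Sigma_J)$ is to be defined by
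\[ \HH^i_J(\Lambda):=\bigoplus_jH^i\bigl(\Gamma_j,R\Gamma_{\text{\'et}}(\Sigma_J,\Lambda)\bigr). \]
The algebra $\T$ of spherical Hecke operators at the good primes different from $p$ acts on it. So does the Weil group $W_K$, through its action on $\Sigma_J$. We call this the \emph{automorphic action} and denote it by $\aut$. Its definition involves only the subgroups $\Gamma_j$ of $G$, and not the algebraic structure of $X$.

Our main result, proved in Section \ref{sec-unif}, is the following.

\begin{theorem}\label{main}
Let $\Lambda=\Z/N\Z$, where $N\geq1$ may be divisible by $p$, and let $J$ and $i$ be arbitrary.
\begin{itemize}
\item[(i)] The group $\HH^i_J(\Lambda)$ is finite, and $\aut$ extends to a continuous action of $\Gal_K$.
\item[(ii)] The Galois action on $X_{\Qb}$ induces a continuous action $\ari$ of $\Gal_E$ on $\HH^i_J(\Lambda)$, the \emph{arithmetic action}, which commutes with $\aut(\Gal_K)$ and with $\T$.
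\item[(iii)] There is a canonical $\T$-linear involution $\iota$ of $\HH^i_J(\Lambda)$ such that
\[ \aut(g)=\iota\circ\ari(g)\circ\iota\qquad\text{for all $g\in\Gal_K$}. \]
It is compatible with changes of $\Lambda$, $U$ and $J$ and with the action of $D^\times$ on the tower.
\end{itemize}
In particular, the automorphic action of the local group $\Gal_K$ extends canonically to the global group $\Gal_E$.
\end{theorem}

The involution has a geometric origin. Let $\Div:=\Spd K/\varphi^\Z$ be the space of divisors of degree one on the Fargues--Fontaine curve, that is, of untilts up to Frobenius. Both $Y:=X_K^\diamondsuit/\varphi^\Z$ and Drinfeld's tower at infinite level, which we denote by $M$, lie over $\Div$.

\begin{theorem}\label{interchange}
Let $Z:=(Y\times M)/G\rightarrow\Div\times\Div$. Over the complement of the diagonal, the exchange of the two factors of $\Div\times\Div$ lifts to a canonical involution $\sigma$ of $Z$. It commutes with $D^\times$ and, as $U$ varies, with $G^\p$.
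\end{theorem}

The bottom of the tower gives the analogue of \cite[Theorem 1.1]{LRV} in all dimensions. Put
\[ H^*_{\rm cl}:=\varinjlim_{G_0}H^*(X_{G_0,\Qb},\Qb_p),\qquad\HH^*:=\Bigl(\varprojlim_r\HH^*_{\cO_D^\times}(\Z/p^r\Z)\Bigr)\otimes_{\Z_p}\Qb_p, \]
and indicate by a subscript the generalized eigenspace of a character $\lambda:\T\rightarrow\Qb_p$.

\begin{theorem}\label{steinberg}
Suppose that $H^*_{{\rm cl},\lambda}$ is concentrated in degree $n-1$, where it is isomorphic to $(\rho\otimes\St)^{\oplus m}$. Here $\St$ is an unramified twist of the Steinberg representation of $G$, and $\rho$ is an irreducible $n$-dimensional representation of $\Gal_E$ whose restriction to $\Gal_K$ is semistable with monodromy operator of rank $n-1$. Then $\HH^*_\lambda$ is concentrated in degree $2n-2$, and for the pair of actions $(\ari,\aut)$ of $\Gal_E\times\Gal_K$ one has
\[ \HH^{2n-2}_\lambda\simeq\bigl(\rho\boxtimes\rho|_{\Gal_K}\bigr)^{\oplus m}. \]
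\end{theorem}

The hypotheses describe the expected contribution of a cuspidal representation that is Steinberg at our prime. For $p$-new forms on Shimura curves over $\Q$ they are classical. In that case the theorem says that the $p$-new part of the cohomology of $\Gamma\backslash(\cH\times\cH_p)$ consists of two copies of that of the Jacobian, which is the Galois-theoretic form of the result of \cite{LRV}. For $n>2$ it recovers from the Ihara groups the entire representation $\rho|_{\Gal_K}$, including the extensions between non-adjacent graded pieces. Consequences for torsion classes and for Scholze's functor are given in \S\ref{sec-torsion}.

Two results of others are essential to the proof. One is the fibre product formula for Shimura varieties, conjectured by Scholze and established by Zhang (\cite{Zh}), by Daniels, van Hoften, Kim and Zhang (\cite{DHKZ1}, \cite{DHKZ2}) and by Kim (\cite{Kim}). The other is Scholze's finiteness theorem for the Lubin--Tate tower (\cite{Sch2}). That paper also contains the closest precedent for Theorem \ref{main}, namely the case of a definite quaternion algebra, where $\BB$ is absent and the mock variety is a true curve by \v{C}erednik--Drinfeld. For $\GL_2(\Q_p)$ much is known about Scholze's functor through the $p$-adic Langlands correspondence (see, e.g., \cite{DPS}). The idea of moving several modifications of a vector bundle independently goes back to Drinfeld. It is basic to \cite{FS}, and it has been applied to the plectic conjecture by Li-Huerta (\cite{LH}) and by Feng, Tamiozzo and Zhang. What we add is that Drinfeld's tower supplies a second modification of the same kind as the one that defines $X$, and that the two can be exchanged with no boundary term. This lets us treat $p$-torsion coefficients, which carry the $\mathcal L$-invariants and to which the sheaf theory of \cite{FS} does not apply.

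We do not prove the algebraicity of Stark--Heegner points. Theorem \ref{main} makes the cohomology of the mock surface global, but it does not do so for the real multiplication cycles on it.

\bigskip

\noindent\emph{Notation and conventions.} We write $\Gal_F$ for the absolute Galois group of a field $F$, $I_K\subset W_K$ for the inertia group, $k$ for the residue field of $C$ and $\varphi$ for the absolute Frobenius of a v-stack. Diamonds are as in \cite{Sch1}. The spaces $\Div$ and $Y$ are defined over $\mathbb F_p$; except in the statement of Theorem \ref{igusa} we base change them to $k$, and products are taken over $\Spd k$. Unless otherwise stated, $\Lambda=\Z/N\Z$.

\section{Equivariant cohomology}

\subsection{Review of the general theory}\label{sec-review}

Let $A$ be a locally profinite group acting continuously on a quasi-separated, locally spatial diamond $V$. As in \cite[\S2]{Sch2}, we consider the site of \'etale $V$-diamonds with a compatible continuous action of $A$, and we denote its topos by $[V/A]$. It maps to the topos $BA$ of smooth $A$-sets. If $A$ is discrete then $H^*([V/A],\Lambda)=H^*(A,R\Gamma(V,\Lambda))$. We use the same notation for towers of schemes and for topological spaces.

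We need the following formal properties. For adic spaces the first three are in \cite[\S2]{Sch2}. All four rest on the compatibility of the \'etale site and its cohomology with cofiltered limits, which for diamonds is \cite[Propositions 11.23 and 14.9]{Sch1}, and on descent for \'etale maps. They hold for all coefficients.

\begin{itemize}
\item[(E1)] If $V'\rightarrow V$ is \'etale and $V'$ is spatial then some compact open $A_0\subset A$ acts compatibly on $V'$, and two such actions agree on an open subgroup. The stalk of a sheaf $\cF$ at a geometric point of $V$ is the colimit of $\cF(A\times^{A_0}V')$ over such neighbourhoods $(V',A_0)$. Stalks detect isomorphisms.
\item[(E2)] If $V$ is spatial and $A$ is compact then $H^b(V,\cF)$ is a smooth $A$-module, there is a spectral sequence $H^a(A,H^b(V,\cF))\Rightarrow H^{a+b}([V/A],\cF)$, and these groups commute with filtered colimits in $\cF$.
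\item[(E3)] If $A\times A'$ acts on $V'$ and $V'\rightarrow V$ is an $A$-equivariant $A'$-torsor then $[V'/(A\times A')]\simeq[V/A]$.
\item[(E4)] Let $A$ be compact and let $f:V\rightarrow V_0$ be an $A$-invariant qcqs map. The strict localization of $V_0$ at a point has the form $S=\Spa(C',C'^+)$ with $C'$ algebraically closed, and the stalk there of the $i$th direct image of $\cF$ under $[V/A]\rightarrow V_{0,\text{\'et}}$ is $H^i([(V\times_{V_0}S)/A],\cF)$.
\end{itemize}

\subsection{Completed cohomology and Ihara groups}

Let $q:[X_{\Qb}/G]\rightarrow BG$ be the structure map and put
\[ \Pi:=Rq_*\Lambda. \]
This is a complex of smooth $\Lambda[G]$-modules with $R\Gamma(G_0,\Pi)=R\Gamma(X_{G_0,\Qb},\Lambda)$. Its cohomology groups
\[ \tilde H^b:=\varinjlim_{G_0}H^b(X_{G_0,\Qb},\Lambda) \]
vanish unless $0\leq b\leq2n-2$, and they are admissible representations of $G$ (see \cite[\S2]{Em} for the $p$-primary part). Making the same construction with $G\times\Gal_E$ in place of $G$, we see that $\Pi$ is represented by a complex of smooth $G\times\Gal_E$-modules. The Hecke correspondences give an action of $\T$ on $\Pi$ in the derived category.

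\begin{lemma}\label{betti}
Let $e_j:B\Gamma_j\rightarrow BG$ be the natural map. Then $\Pi\simeq\bigoplus_jRe_{j*}\Lambda$.
\end{lemma}

\begin{proof}
There is a morphism $[X(\C)/G]\rightarrow[X_{\Qb}/G]$ over $BG$. By Artin's comparison theorem for the varieties $X_{G_0}$, the derived direct images of $\Lambda$ on $BG$ agree. By \eqref{complex} one has $[X(\C)/G]=\coprod_j[\BB/\Gamma_j]$, and the map from $[\BB/\Gamma_j]$ to $BG$ factors through $e_j$. The lemma follows because $\BB$ is contractible.
\end{proof}

Observe that for every compact open $G_0\subset G$ the sets $\Gamma_j\backslash G/G_0$ are finite, and that the groups $g^{-1}\Gamma_jg\cap G_0$ are the fundamental groups of the components of $X_{G_0}(\C)$. These components are compact aspherical manifolds, so the cohomology of these groups commutes with filtered colimits.

\section{Drinfeld's tower and mock Shimura varieties}

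\subsection{Modifications of vector bundles}

For a perfectoid space $S$ of characteristic $p$, let $\cC_S$ be the base change from $\Q_p$ to $K$ of the Fargues--Fontaine curve of $S$. An untilt of $S$ over $K$ defines a Cartier divisor on $\cC_S$, and this identifies $\Div$ with the sheaf of divisors of degree one (\cite[\S II.1]{FS}). The map $\Spd C\rightarrow\Div$ is a $W_K$-torsor, where $w\in W_K$ acts by its natural action composed with the power of $\varphi$ that makes it $k$-linear (\cite[\S IV.7]{FS}). A subscript $C$ will denote base change along this map.

For $x\in\Div(S)$ we write $\cE\subset_x\cE'$ for an injection of vector bundles of rank $n$ on $\cC_S$ whose cokernel is a line bundle on the divisor $x$. Let $\cE_0:=\cO(-1/n)$ be the stable bundle of rank $n$ and degree $-1$, and let $D:=\End(\cE_0)$. The next lemma is the well-known reason why the Gross--Hopkins period map is surjective.

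\begin{lemma}\label{trivial}
If $\cE_0\subset_x\cE_1$ then $\cE_1$ is trivial at every geometric point of $S$. Hence the isomorphisms $\cO^n\simeq\cE_1$ form a pro-\'etale $G$-torsor on $S$.
\end{lemma}

\begin{proof}
At a geometric point $\cE_1$ has degree $0$. A subbundle of positive degree would meet $\cE_0$ in a non-zero subsheaf of degree at least $0$, which is impossible. So $\cE_1$ is semistable of slope $0$, and it is trivial by the classification of vector bundles (\cite[Theorem II.2.14]{FS}). The second claim follows from \cite[Theorem III.2.4]{FS}.
\end{proof}

Consider the sheaves
\[ M:=\{(x,\ \cE_0\subset_x\cO^n)\},\qquad P:=\{(x,\ \cE_0\subset_x\cE_1)\} \]
over $\Div$. The group $G\times D^\times$ acts on $M$. By Lemma \ref{trivial} the map $M\rightarrow P$ is a $G$-torsor, and $P_C$ is the diamond of $\PP^{n-1}_C$. By \cite[\S\S6--7]{SW1} and \cite[Lectures 23--24]{SW2}, $M_C$ is both Drinfeld's space and, after dualizing the bundles, the Lubin--Tate space at infinite level. Thus
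\[ M_C/J=\Sigma_J^\diamondsuit. \]
This fixes our normalization of the actions of $G$, $D^\times$ and $W_K$ on the tower. By (E3) there are equivalences
\begin{equation}\label{twotowers}
[\Sigma_J/G]\simeq[M_C/(G\times J)]\simeq[P_C/J].
\end{equation}
For a smooth representation $\pi$ of $G$, or a complex of such, let $\cF_\pi$ be its pull-back from $BG$ to this topos. Up to the automorphism $g\mapsto{}^tg^{-1}$ of $G$, this is the sheaf studied in \cite{Sch2}.

\begin{theorem}[Scholze]\label{finiteness}
Let $\pi$ be an admissible smooth $\Lambda[G]$-module. Then $H^a(\PP^{n-1}_C,\cF_\pi)$ is an admissible representation of $D^\times$, and it does not change when $C$ is replaced by a complete algebraically closed extension.
\end{theorem}

By d\'evissage one may take $N$ to be prime. For $N=p$ this is \cite[Theorem 1.1]{Sch2}. For $N\neq p$ it follows from \cite[Theorems V.7.1 and IX.2.2]{FS} and \cite[Theorem 19.5]{Sch1}.

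\subsection{The arithmetic action}

\begin{proposition}\label{mock}
There is a canonical isomorphism $H^i([P_C/J],\cF_\Pi)\simeq\HH^i_J(\Lambda)$, equivariant for $\T$ and for $W_K$ acting through $M_C$.
\end{proposition}

\begin{proof}
Fix $j$ and write $\Gamma=\Gamma_j$, $e=e_j$. Let $e':[\Sigma_J/\Gamma]\rightarrow[\Sigma_J/G]$ be the natural map. By \eqref{twotowers} and Lemma \ref{betti}, it suffices to show that the base change map
\[ \cF_{Re_*\Lambda}\lra Re'_*\Lambda \]
is an isomorphism. By (E1), on the stalks at a geometric point $y$ and in degree $i$ it is the colimit of the maps
\[ \bigoplus_{g\in\Gamma\backslash G/G_0}H^i(\Gamma_g,\Lambda)\lra\bigoplus_{g\in\Gamma\backslash G/G_0}H^i([V/\Gamma_g],\Lambda),\qquad\Gamma_g:=g^{-1}\Gamma g\cap G_0, \]
where $V$ is a connected affinoid \'etale neighbourhood of $y$ with an action of $G_0$. The right hand side is the abutment of a spectral sequence with
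\[ E_2^{a,b}=\bigoplus_gH^a\bigl(\Gamma_g,H^b(V,\Lambda)\bigr)=H^a\bigl(\Gamma,\Coind_{G_0}^GH^b(V,\Lambda)\bigr), \]
and the left hand side is the row $b=0$. So we must show that the other rows vanish in the colimit.

Let $b>0$. The smooth $G_0$-module $H^b(V,\Lambda)$ is the union of its finite submodules. By the observation following Lemma \ref{betti}, any class in $E_2^{a,b}$ comes from $H^a(\Gamma,\Coind_{G_0}^GA)$ for one such submodule $A$. Since $b>0$ and $A$ is finite, $A$ maps to zero in $H^b(V',\Lambda)$ for some smaller neighbourhood $V'$ of $y$. The transition map to a pair $(V',G_0')$ kills $\Coind_{G_0}^GA$, hence it kills the class.
\end{proof}

\begin{proof}[Proof of parts {\rm (i)} and {\rm (ii)} of Theorem \ref{main}]
Proposition \ref{mock} gives a spectral sequence
\begin{equation}\label{ss}
H^a\bigl([P_C/J],\cF_{\tilde H^b}\bigr)\Longrightarrow\HH^{a+b}_J(\Lambda).
\end{equation}
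Its terms are finite by (E2) and Theorem \ref{finiteness}, because an admissible $\Lambda$-representation of a compact $p$-adic Lie group has finite cohomology groups. The inertia group acts smoothly by (E2). A smooth action of $W_K$ on a finite group extends to $\Gal_K$, and this proves (i).

Define $\ari$ by letting $\Gal_E$ act on $\Pi$. By functoriality it commutes with $\aut$ and with $\T$. It is continuous because $\Pi$ is a filtered union of complexes on which $\Gal_E$ acts through finite quotients.
\end{proof}

\section{A Shimura variety with two legs}

\subsection{Igusa stacks}

Let $\Sh$ be the Shimura variety with infinite level at all primes, so that $\Sh\rightarrow X$ is a $U$-torsor. Let $\Bun_\bG$ be the stack of $\bG_{\Q_p}$-bundles on the Fargues--Fontaine curve, and let $\Gr\rightarrow\Spd K$ be the space of modifications of type $\mu^{-1}$ of the trivial bundle. The absolute Frobenius of $\Bun_\bG$ is canonically isomorphic to the identity, since the Frobenius of $S$ induces the identity on the curve.

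\begin{theorem}[Zhang; Daniels--van Hoften--Kim--Zhang]\label{igusa}
There are a v-stack $\Igs\rightarrow\Bun_\bG$ with an action of $\bG(\A_f^p)$ and a $\bG(\A_f)$-equivariant isomorphism
\[ \Sh_K^\diamondsuit\simeq\Igs\times_{\Bun_\bG}\Gr \]
over $\Spd K$. The automorphism $\varphi\times\mathrm{id}$ of the fibre product is trivial.
\end{theorem}

These properties are the definition of an Igusa stack in \cite{Kim}. Existence is proved in \cite{Zh} and \cite{DHKZ1} for PEL and Hodge type, and in \cite[Theorem 4.4.1]{DHKZ2} for abelian type. As our varieties are proper, they coincide with their loci of good reduction.

Let $\mathcal I$ be the fibre of $\Igs$ over the trivial $G'$-bundle; the group $G^\p$ acts on it. A point $a\in\mathcal I(S)$ determines a vector bundle $\cE_a$ of rank $n$ on $\cC_S$.

\begin{proposition}\label{oneleg}
The sheaf $Y_\infty:=\Sh_K^\diamondsuit/\varphi^\Z$ parametrizes the triples $(x,\ a,\ \cO^n\subset_x\cE_a)$ with $x\in\Div$ and $a\in\mathcal I$. The group $G$ acts through $\cO^n$, and $G^\p$ acts through $a$.
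\end{proposition}

\begin{proof}
By (H2), a point of $\Gr$ is an untilt over $K$, with divisor $x$, together with a modification $\cO^n\subset_x\cE$; the $G'$-bundle is left unchanged. So Theorem \ref{igusa} describes $\Sh_K^\diamondsuit$ by the same triples, with $x$ replaced by an untilt. By the last assertion of that theorem, the absolute Frobenius of $\Sh_K^\diamondsuit$ is $\mathrm{id}\times\varphi$. This map applies Frobenius to the untilt and leaves $x$, $a$ and the injection $\cO^n\rightarrow\cE_a$ unchanged.
\end{proof}

\subsection{Proof of Theorem \ref{interchange}}

It is enough to construct a $G^\p\times D^\times$-equivariant involution on $Z_\infty:=(Y_\infty\times M)/G$ away from the diagonal, because $Z=Z_\infty/U$. By Proposition \ref{oneleg}, a point of $Y_\infty\times M$ consists of $x_1$, $x_2$, $a$ and a chain $\cE_0\subset_{x_2}\cO^n\subset_{x_1}\cE_a$. Dividing by $G$ replaces $\cO^n$ by a bundle that is trivial at all geometric points. By Lemma \ref{trivial} this condition is automatic. Therefore
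\[ Z_\infty=\bigl\{(x_1,\ x_2,\ a,\ \cE_0\subset_{x_2}\cE_1\subset_{x_1}\cE_a)\bigr\}, \]
with \emph{no condition} on $\cE_1$.

Take an $S$-point with $x_1\neq x_2$ at every geometric point of $S$. The two divisors are then disjoint, so $\cC_S$ is covered by $\cC_S-x_1$ and $\cC_S-x_2$. On the intersection of these open sets the composite $\cE_0\rightarrow\cE_a$ is an isomorphism. Use it to glue
\[ \cE_1':=\begin{cases}\cE_0&\text{on $\cC_S-x_1$},\\ \cE_a&\text{on $\cC_S-x_2$}.\end{cases} \]
We obtain injections $\cE_0\rightarrow\cE_1'\rightarrow\cE_a$. On $\cC_S-x_2$ the first one is $\cE_0=\cE_1\subset_{x_1}\cE_a$ and the second one is the identity. On $\cC_S-x_1$ the first one is the identity and the second one is $\cE_0\subset_{x_2}\cE_1=\cE_a$. Hence we may define
\[ \sigma(x_1,\ x_2,\ a,\ \cE_0\subset_{x_2}\cE_1\subset_{x_1}\cE_a):=(x_2,\ x_1,\ a,\ \cE_0\subset_{x_1}\cE_1'\subset_{x_2}\cE_a). \]
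Since $\cE_1$ is $\cE_0$ on $\cC_S-x_2$ and $\cE_a$ on $\cC_S-x_1$, we have $\sigma^2=1$. The construction is functorial in $a$ and in $\cE_0$, so $\sigma$ commutes with $G^\p\times D^\times$. \qed

\begin{remark}
Properness was used only to quote Theorem \ref{igusa}. By \cite{Kim}, that theorem holds on the whole of a Shimura variety of Hodge type. So Theorem \ref{interchange} is also true for open modular curves, which is Darmon's original setting.
\end{remark}

\section{The $p$-adic uniformization}\label{sec-unif}

\subsection{The main theorem}

Set $B:=\Spd C\times\Spd C$, a torsor over $\Div\times\Div$ under $W_K\times W_K$, and let
\[ \tilde Z:=(X_C^\diamondsuit\times M_C)/G\lra B \]
be the pull-back of $Z$. After the pro-\'etale base change $M_C\rightarrow P_C$, the map $\tilde Z\rightarrow\Spd C\times P_C$ becomes a base change of $X_C^\diamondsuit\rightarrow\Spd C$. So it is representable in spatial diamonds (\cite[Proposition 13.4]{Sch1}), and the same holds for $\tilde Z\rightarrow B$. Write $f:[\tilde Z/J]\rightarrow B_{\text{\'et}}$ for the induced map. The key step is the following result, which says that every fibre of $f$ has the cohomology of the mock Shimura variety.

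\begin{theorem}\label{constant}
The sheaf $R^if_*\Lambda$ is canonically the constant sheaf with value $\HH^i_J(\Lambda)$. An element $(w_1,w_2)\in W_K\times W_K$ acts on the constant sections by $\ari(w_1)\aut(w_2)$.
\end{theorem}

Before proving it, we explain why it implies Theorem \ref{main}. Let $B^\circ\subset B$ be the inverse image of the complement of the diagonal.

\begin{lemma}\label{connected}
Let $L/K$ be a finite extension. A locally constant function on $|B^\circ|$ that is invariant under $1\times W_L$ is constant.
\end{lemma}

\begin{proof}
Let $L_\infty\subset C$ be the completion of the maximal abelian extension of $L$. By Lubin--Tate theory its tilt is $k(\!(t^{1/p^\infty})\!)$. Thus $\Delta:=\Spd C\times\Spd L_\infty$ is the perfection of the punctured open unit disc over $C^\flat$, and $B\rightarrow\Delta$ is a torsor under a compact subgroup of $1\times W_L$. The function descends to a locally constant function on the image $\Delta^\circ$ of $B^\circ$.

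The complement of $B^\circ$ is $\Spd C\times_{\Div}\Spd C$, the union of the graphs of the elements of $W_K$. So the complement of $\Delta^\circ$ consists of $C^\flat$-rational points. A locally constant function on $\Delta^\circ$ comes from a continuous function on the corresponding subset of the Berkovich punctured disc. That subset is path connected, since rational points are end points of the Berkovich tree.
\end{proof}

\begin{proof}[Proof of part {\rm (iii)} of Theorem \ref{main}]
By Theorem \ref{constant}, $\mathcal A:=H^0(B^\circ,R^if_*\Lambda)$ is the group of locally constant functions from $|B^\circ|$ to $\HH^i_J(\Lambda)$. The involution $\sigma$ lifts to a $J$-equivariant involution of $\tilde Z|_{B^\circ}$ covering the exchange of the factors of $B$. It therefore induces an involution $\sigma^*$ of $\mathcal A$ with
\begin{equation}\label{flip}
\sigma^*\circ(w_1,w_2)=(w_2,w_1)\circ\sigma^*.
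\end{equation}
As $\HH^i_J(\Lambda)$ is finite, there is a finite extension $L/K$ such that $W_L$ acts trivially on it through both $\ari$ and $\aut$. By Lemma \ref{connected}, the invariants of $W_L\times W_L$ in $\mathcal A$ are exactly the constant functions. By \eqref{flip} they are preserved by $\sigma^*$.

Let $\iota$ be the restriction of $\sigma^*$ to the constant functions. Then \eqref{flip} gives $\aut(w)=\iota\circ\ari(w)\circ\iota$ for $w\in W_K$, and hence for $w\in\Gal_K$ by density. The involution $\sigma$ commutes with $G^\p\times D^\times$, and the identification of Theorem \ref{constant}, constructed below, is natural in $\Lambda$ and compatible with pull-backs and traces under changes of level. This gives the remaining assertions.
\end{proof}

\subsection{Proof of Theorem \ref{constant}}

By (E3) we have $[\tilde Z/J]=[(X_C^\diamondsuit\times M_C)/(G\times J)]$. The two projections give morphisms
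\[ u:[\tilde Z/J]\lra[X_{\Qb}/G],\qquad h:[\tilde Z/J]\lra[P_C/J] \]
over $BG$. Pulling back the adjunction map $q^*\Pi\rightarrow\Lambda$ along $u$ yields a map $h^*\cF_\Pi\rightarrow\Lambda$, and hence
\[ \alpha:\HH^i_J(\Lambda)=H^i([P_C/J],\cF_\Pi)\lra H^i([\tilde Z/J],\Lambda). \]

Let us check that $\alpha$ is equivariant. The second copy of $W_K$ acts through $M_C$, which gives $\aut$ by definition. The first copy acts on $X_C^\diamondsuit=Y\times_{\Div}\Spd C$ by the usual Galois action composed with a power of the absolute Frobenius of $X_C^\diamondsuit$. The latter commutes with all maps of diamonds, so the endomorphism of $[X_C^\diamondsuit/G]$ that it induces is canonically isomorphic to the identity over $BG$. Hence the first copy acts through $\ari$.

It remains to show that $\alpha$ induces an isomorphism on stalks. Let $S=\Spa(C',C'^+)$ be a strict localization of $B$, and put $\tilde Z_S:=\tilde Z\times_BS$. By (E4) we must show that
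\[ H^i([P_C/J],\cF_\Pi)\lra H^i([\tilde Z_S/J],\Lambda) \]
is bijective, and by the spectral sequence of (E2) we may drop $J$. The second projection $S\rightarrow\Spd C$ defines an untilt $(C_2,C_2^+)$ over $C$. Let $P_S$ be the projective space of dimension $n-1$ over it. Then $h$ induces a qcqs map $h_S:\tilde Z_S\rightarrow P_S$, and our map factors as
\begin{equation}\label{factor}
H^i(P_C,\cF_\Pi)\lra H^i(P_S,\cF_\Pi)\lra H^i(P_S,Rh_{S*}\Lambda).
\end{equation}

\begin{lemma}
The map $\cF_\Pi\rightarrow Rh_{S*}\Lambda$ is an isomorphism on $P_S$.
\end{lemma}

\begin{proof}
Let $S'$ be a strict localization of $P_S$. The pro-\'etale $G$-torsor $M_C\rightarrow P_C$ is trivial over $S'$. A trivialization identifies the stalk of $\cF_\Pi$ with $\Pi$, and it identifies $\tilde Z_S\times_{P_S}S'$ with $X_C^\diamondsuit\times_{\Spd C}S'$, where $S'$ maps to $\Spd C$ through the \emph{first} projection of $B$. Let $(C_1,C_1^+)$ be the corresponding untilt of $S'$. By (E4), the map on stalks in degree $b$ is the colimit over $G_0$ of the pull-back maps
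\[ H^b(X_{G_0,\Qb},\Lambda)\lra H^b\bigl(X_{G_0}\times\Spa(C_1,C_1^+),\Lambda\bigr). \]
Since $X_{G_0}$ is proper, these are isomorphisms by Huber's comparison theorem \cite[Theorem 3.7.2]{Hub}, which holds for all torsion coefficients.
\end{proof}

\begin{lemma}
The first map in \eqref{factor} is an isomorphism.
\end{lemma}

\begin{proof}
The complex $\Pi$ is bounded with admissible cohomology, so we may replace it by an admissible representation $\pi$. Let $\jmath:\PP^{n-1}_{C_2}\rightarrow P_S$ be the base change of $\Spa(C_2,\cO_{C_2})\rightarrow\Spa(C_2,C_2^+)$; it is qcqs. By Theorem \ref{finiteness}, the composite
\[ H^i(P_C,\cF_\pi)\lra H^i(P_S,\cF_\pi)\lra H^i(\PP^{n-1}_{C_2},\cF_\pi) \]
is an isomorphism. It therefore suffices to prove that $\cF_\pi\simeq R\jmath_*\jmath^*\cF_\pi$.

Let $S'=\Spa(C'',C''^+)$ be a strict localization of $P_S$. The sheaf $\cF_\pi$ is constant on $S'$. The inverse image of $S'$ under $\jmath$ is obtained by replacing $C''^+$ with a larger valuation ring contained in $\cO_{C''}$. It is thus non-empty and strictly local, so its cohomology is $\pi$, placed in degree $0$. We conclude by (E4).
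\end{proof}

The two lemmas prove Theorem \ref{constant}, and with it Theorem \ref{main}. \qed

\subsection{Torsion classes and Scholze's functor}\label{sec-torsion}

Extend $\aut$ to $\Gal_E$ by the formula $\aut(g):=\iota\circ\ari(g)\circ\iota$. Relations between Hecke and Galois operators on the cohomology of $X$, such as the Eichler--Shimura relation, now pass to the automorphic action. No localization is needed, so Eisenstein classes are included.

\begin{proposition}
Let $\mathfrak a$ be the annihilator of $\bigoplus_b\tilde H^b$ in $\T[\Gal_E]$. Then $\mathfrak a^{2n-1}$ annihilates $\HH^i_J(\Lambda)$ under the automorphic action, for all $i$ and $J$.
\end{proposition}

\begin{proof}
Under the arithmetic action $\mathfrak a$ kills every term of \eqref{ss}, and at most $2n-1$ rows are non-zero. Now conjugate by $\iota$.
\end{proof}

For a sharper statement, let $\Lambda=\Z/p^r\Z$ and let $\m$ be a maximal ideal of $\T$. Assume that $\tilde H^b_\m=0$ for $b\neq n-1$ and that
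\[ \tilde H^{n-1}_\m\simeq\rho\otimes_T\pi. \]
Here $T$ is a complete noetherian local ring with finite residue field in which $\T$ has dense image, $\rho:\Gal_E\rightarrow\GL_n(T)$ is continuous, and $\pi$ is a smooth $T[G]$-module that is a union of $T$-modules of finite length. For Shimura curves over $\Q$ this holds for every non-Eisenstein $\m$ in the support (\cite{Car}; see also \cite[\S5]{Sch2}).

\begin{proposition}
Let $\mathcal S:=H^a([P_C/J],\cF_\pi)$, and let $\mathcal S_0$ be the same $T$-module with trivial Galois action. There is an isomorphism of $T[\Gal_K]$-modules
\[ \mathcal S^{\oplus n}\simeq\rho|_{\Gal_K}\otimes_T\mathcal S_0. \]
If the reduction of $\rho|_{\Gal_K}$ has only scalar endomorphisms then $\mathcal S\simeq\rho\otimes_T\Hom_{T[\Gal_K]}(\rho,\mathcal S)$. The same holds for the value $H^a(\PP^{n-1}_C,\cF_\pi)$ of Scholze's functor.
\end{proposition}

\begin{proof}
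By \eqref{ss} we have $\HH^{a+n-1}_J(\Lambda)_\m=\rho\otimes_T\mathcal S$, with $\ari$ acting on the first factor and $\aut(\Gal_K)$ on the second. This module is finite and $\T$ is dense in $T$, so $\iota$ is $T$-linear. It is the required isomorphism.

Now assume that the reduction has only scalar endomorphisms, and let $A$ be a $T$-module of finite length. The injection $A\rightarrow\Hom_{T[\Gal_K]}(\rho,\rho\otimes_TA)$ is bijective, since by left exactness the length of the target is at most that of $A$. Hence the evaluation map $\rho\otimes_T\Hom_{T[\Gal_K]}(\rho,-)\rightarrow(-)$ is bijective on $\rho\otimes_T\mathcal S_0$, and so on its direct summand $\mathcal S$. The last assertion follows by taking the colimit over $J$.
\end{proof}

\subsection{Proof of Theorem \ref{steinberg}}

Take $J=\cO_D^\times$, so that $\Sigma_J=\Omega\times\Z$. The group $G$ acts transitively on $\Z$ with stabilizer $G^0:=\{g\mid\det g\in\cO_K^\times\}$, and $I_K$ acts trivially on $\Z$. By \cite[Theorem 1.1]{CDN},
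\[ H^b(\Omega,\Z/p^r\Z)\simeq\Hom(\Sp_b,\Z/p^r\Z)(-b)\qquad(0\leq b\leq n-1), \]
and the cohomology vanishes in higher degrees. Here $\Sp_b$ is an integral generalized Steinberg representation, attached to a parabolic subgroup with $b+1$ blocks. Thus $\Sp_0$ is trivial and $\Sp_{n-1}$ is the Steinberg representation.

\begin{lemma}\label{filtration}
The space $\HH^*_\lambda$ is concentrated in degree $2n-2$. The space $W:=\HH^{2n-2}_\lambda$ has a filtration $0=F_{-1}\subset F_0\subset\dots\subset F_{n-1}=W$, stable under $\aut(I_K)$, with the following properties.
\begin{itemize}
\item[(i)] Each $\gr_b:=F_b/F_{b-1}$ has dimension $nm$, and $\aut(I_K)$ acts on it by $\chi^{-b}$, where $\chi$ is the cyclotomic character.
\item[(ii)] The subspace $F_0$ is stable under $\ari(\Gal_E)$, and for this action $F_0\simeq\rho^{\oplus m}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $V_b$ be the compact induction of $\Sp_b$ from $G^0$ to $G$. The definition of $\HH^*_J$ gives a spectral sequence
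\[ E_2^{a,b}=\bigoplus_jH^a\bigl(\Gamma_j,\Hom(V_b,\Z/p^r\Z)\bigr)(-b)\Longrightarrow\HH^{a+b}_J(\Z/p^r\Z), \]
equivariant for $\T$ and $\aut(I_K)$. By \cite[\S6]{SS}, $V_b$ has a finite resolution by finite sums of modules compactly induced from finitely generated abelian groups with a smooth action of a compact open subgroup. Hence $V_b$ has a resolution by finitely generated free $\Z[\Gamma_j]$-modules. So the terms are finite, and after passing to the limit over $r$ and tensoring with $\Qb_p$ we may replace $\Z/p^r\Z$ by $\Qb_p$.

As in Lemma \ref{betti}, the complex $\bigoplus_jRe_{j*}\Qb_p$ has cohomology $H^*_{\rm cl}$. By adjunction and by our hypothesis, the $\lambda$-part of $E_2^{a,b}$ is
\[ \Ext^{a-n+1}_{G^0}(\Sp_b\otimes\Qb_p,\St)^{\oplus nm}(-b). \]
This $\Ext$ group of smooth representations is one-dimensional if $a-n+1=n-1-b$ and is zero otherwise (\cite{Dat}, \cite{Orl}). So only the total degree $2n-2$ occurs, and we obtain a filtration satisfying (i).

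The edge map with image $F_0$ is the pull-back along $\Omega\times\Z\rightarrow\Z$. Under Proposition \ref{mock} it is the map $H^*(G^0,\Pi)\rightarrow H^*([\Sigma_J/G],\cF_\Pi)$, which is functorial in $\Pi$ and hence commutes with $\ari$. The group $G^0$ acts on the Bruhat--Tits building with a chamber as strict fundamental domain. This gives a $\T[\Gal_E]$-equivariant spectral sequence
\[ E_1^{a,b}=\bigoplus_{\dim\tau=a}H^b(X_{G_\tau,\Qb},\Z/p^r\Z)\Longrightarrow H^{a+b}(G^0,\Pi), \]
where $\tau$ runs over the faces of the chamber and $G_\tau$ is the corresponding parahoric subgroup. The representation $\St$ has a line of Iwahori invariants and no invariants under larger parahoric subgroups. After passing to $\Qb_p$ and to the $\lambda$-part, the only non-zero term is therefore $E_1^{n-1,n-1}\simeq\rho^{\oplus m}$. This proves (ii).
\end{proof}

Call a $p$-adic representation of $I_K$ \emph{ordinary} if it has an increasing filtration with $I_K$ acting on $\gr_b$ by $\chi^{-b}$. The characters $\chi^{-b}$ being distinct, the filtration is functorial and the functor $\gr$ is exact and faithful. Ordinary representations are semistable, and the monodromy operator induces functorial maps $\mathcal N:\gr_b(b)\rightarrow\gr_{b-1}(b-1)$ (\cite{PR}). We apply this to $W$ with the action $\aut$. Since $\ari(\Gal_E)$ commutes with $\aut(I_K)$, it preserves the filtration and commutes with $\mathcal N$.

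\begin{lemma}\label{monodromy}
The maps $\mathcal N:\gr_b(b)\rightarrow\gr_{b-1}(b-1)$ are isomorphisms for $1\leq b\leq n-1$.
\end{lemma}

\begin{proof}
By Theorem \ref{main} and Lemma \ref{filtration}, the subspace $\iota F_0$ is stable under $\aut(\Gal_K)$ and is isomorphic to $\rho|_{\Gal_K}^{\oplus m}$. In particular $\rho|_{I_K}$ is ordinary, with graded pieces in degrees between $0$ and $n-1$. Its monodromy operator has rank $n-1$, so each of these pieces is a line and $\mathcal N^{n-1}$ maps the top one onto $\gr_0(\rho)=\rho^{I_K}$.

It follows that the image of $\mathcal N^{n-1}:\gr_{n-1}(n-1)\rightarrow F_0$ contains $\gr_0(\iota F_0)=F_0\cap\iota F_0$. Now $F_0$ is the space of invariants of $\aut(I_K)$, so $\iota F_0$ is the space of invariants of $\ari(I_K)$. Thus $F_0\cap\iota F_0$ is the subspace $(\rho^{I_K})^{\oplus m}$ of $F_0\simeq\rho^{\oplus m}$. As $\rho$ is irreducible, this subspace generates $F_0$ under $\ari(\Gal_E)$. Hence $\mathcal N^{n-1}$ is surjective. All the graded pieces have the same dimension, so each map $\mathcal N$ is bijective.
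\end{proof}

We can now finish the proof. By Lemmas \ref{filtration} and \ref{monodromy}, every $\gr_b$ is isomorphic to $\rho^{\oplus m}$ for the arithmetic action. The kernel of the surjection $\Qb_p[\Gal_E]\rightarrow\End_{\Qb_p}(\rho)$ thus acts by zero on $\gr\,W$. Since $\gr$ is faithful, it acts by zero on $W$. Therefore $W\simeq\rho\otimes W'$, where $W'$ has dimension $nm$, with $\ari$ acting on $\rho$ and $\aut(\Gal_K)$ acting on $W'$. The involution $\iota$ gives
\[ W'^{\,\oplus n}\simeq\rho|_{\Gal_K}^{\oplus nm}, \]
and by the Krull--Schmidt theorem $W'\simeq\rho|_{\Gal_K}^{\oplus m}$. \qed

\begin{remark}
An endomorphism of $\rho|_{\Gal_K}$ is determined by its action on the graded lines and commutes with $\mathcal N$, so it is a scalar. Consequently $\iota$ acts on $W=\rho\otimes\rho\otimes\Qb_p^m$ as the exchange of the first two factors, tensored with an involution of the third. The two actions of the global group on $W$ therefore commute, and $W$ is a representation of $(\Gal_E\times\Gal_E)\rtimes\Z/2\Z$. This is the kind of structure that the plectic conjecture predicts for a Hilbert modular surface, and on which the analogy of \cite{DF} is modelled.
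\end{remark}

\end{document}
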